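\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\arc}{\mathrm{arc}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Functoriality of the $\SO(2N+2)$ link homology]{Total factorizations, unoriented cobordisms and the functoriality of the $\SO(2N+2)$ link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Khovanov and Rozansky constructed a complex designed to categorify the $\SO(2N+2)$ Kauffman polynomial and proved its invariance under the first two Reidemeister moves. We show that this complex is a functor on unoriented framed links and smooth cobordisms in $S^3\times[0,1]$, orientable or not, with no sign or scalar ambiguity. This holds for every $N\ge1$, for the equivariant potential, and with coefficients in $\Z[1/(4N+2)]$. On the way we prove their conjectures on the third Reidemeister move and on the $\Z_2$-degree.
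\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The $\SO(2N+2)$ complex and link cobordisms}
Fix $N\ge1$. The $\SO(2N+2)$ Kauffman polynomial of an unoriented framed link can be computed by replacing each crossing with
\begin{equation}\label{e:KV}
q\,\gamma_- - V+q^{-1}\gamma_+,
\end{equation}
where $\gamma_\pm$ are its two smoothings and $V$ is a 4-valent vertex \cite{KV}. Khovanov and Rozansky \cite{KR} lifted this formula to a complex of $\Z_2\times\Z$-graded rational vector spaces, using matrix factorizations of the Gukov--Walcher potential $xy^2+x^{2N+1}$ \cite{GW}. They proved invariance under the second Reidemeister move and, up to a shift, under the first. They conjectured invariance under the third move and the purity of the $\Z_2$-degree.

Our goal is to extend their construction from links to surfaces. We work with
\begin{gather*}
\Lambda=\Z[\tfrac1{4N+2}],\qquad k=\Lambda[a_1,\dots,a_N,b],\\
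W(x,y)=xy^2+2by+w(x),\qquad w(x)=x^{2N+1}+\sum_{j=1}^N a_jx^{2N+1-2j}.
\end{gather*}
The $q$-degrees of $x,y,a_j,b$ are $2,2N,4j,2N+2$. The construction of \cite{KR}, applied to $W$, gives a complex $C(L)$ of $k$-modules. Their complex is $C(L)\otimes_k\Q$, where $a_j,b\mapsto0$.

Links are unoriented, lie in $\mathbb R^3\subset S^3$, have a generic projection and carry the blackboard framing. A cobordism is a smooth compact surface $\Sigma\subset S^3\times[0,1]$ between two links, not necessarily orientable. Let $e(\Sigma)$ be its normal Euler number relative to the framings of the ends; its sign is fixed in subsection~\ref{s:movies}.

\begin{theorem}\label{t:main}
To every cobordism $\Sigma$ from $L_0$ to $L_1$ one can assign a homotopy class of chain maps
\[
C(\Sigma):C(L_0)\longrightarrow C(L_1)
\]
of homological degree $e(\Sigma)$ and $q$-degree $-2N\chi(\Sigma)-(2N+1)e(\Sigma)$. This class depends only on the isotopy class of $\Sigma$ in $S^3\times[0,1]$ relative to the boundary. The assignment respects identities and composition, and takes split unions to tensor products.
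\end{theorem}

The first step is the invariance of the complex itself.

\begin{theorem}\label{t:inv}
The chain modules of $C(L)$ are finitely generated and free over $k$, and their $\Z_2$-degree equals the number of crossings of $L$ modulo $2$. The homotopy type of $C(L)$ is preserved by the second and third Reidemeister moves and is shifted by the first. Its graded Euler characteristic is the $\SO(2N+2)$ Kauffman polynomial. In particular, Conjectures~1.3 and~1.4 of \cite{KR} hold.
\end{theorem}

Both theorems survive any base change from $k$. The construction also gives information about the maps. Let $J=k[x,y]/(\partial_xW,\partial_yW)$.

\begin{theorem}\label{t:tqft}
\emph{(a)} For a link $L$ with $\ell$ components there is a spectral sequence with second page $H(C(L))$ which converges to $J^{\otimes\ell}$, up to a degree shift. It is functorial from the second page on. On the limit, an oriented cobordism acts as in the two-dimensional field theory of the Frobenius algebra $J$, and a non-orientable cobordism acts by zero.

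\emph{(b)} Suppose that, when all crossings of $L$ are smoothed as $\gamma_+$, each crossing joins two different circles. Then the corresponding state surface, viewed as a cobordism $\emptyset\to L$, induces a non-zero map on homology, both over $k$ and over $\Q$.
\end{theorem}

Part (b) applies to the M\"obius band bounded by one of the two trefoils. Thus the functor is non-trivial on non-orientable surfaces for every $N$.

We do not treat the primes dividing $4N+2$. Modulo such a prime the Jacobi algebra of $xy^2+x^{2N+1}$ is infinite-dimensional, so an integral theory would require a modified construction.

\subsection{Related results}
Khovanov homology is functorial up to sign \cite{Ja,Kh,BN}, and the $\mathfrak{sl}_n$ homology was shown to be functorial up to a scalar in \cite{KR1}. For oriented cobordisms the ambiguity was removed in \cite{CMW,Ca,Bl,ETW}. Morrison, Walker and Wedrich \cite{MWW} passed from $\mathbb R^3$ to $S^3$. For non-orientable cobordisms, Lipshitz and Sarkar \cite{LS} proved functoriality of Khovanov homology up to sign, and observed that in their setting the sign is essential. Webster \cite{We} categorified all quantum knot invariants, including the present one, by a different method; we do not compare the two constructions.

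\subsection{The outline of the proof}
The complex of a tangle diagram $T$ has two differentials: that of the matrix factorizations, and that of the cube of resolutions. Their sum defines a filtered factorization $\wh T$. If we forget the filtration, every crossing becomes a virtual crossing. Hence the unfiltered homotopy type of $\wh T$ depends only on the abstract 1-manifold underlying $T$.

A Reidemeister move therefore has a tautological unfiltered map. We show that this map lifts uniquely to a filtered one. For the third move the obstructions vanish by parity and by a computation at generic values of $a_j,b$. The same uniqueness reduces each movie move to an identity between abstract surfaces.

In type $A$ the sum of the two differentials was studied by Rasmussen \cite{Ra}. Our notion of filtered homotopy is the ``1-homotopy'' used by Ballinger \cite{Ba} for $\mathfrak{sl}_2$. Normalizing maps by their effect on the underlying permutation goes back to Rouquier \cite{Ro}, and the use of simple tangles in movie moves to \cite{Kh,BN}. The decomposition by critical points follows Lee and Gornik \cite{Lee,Go}. The separation of inner and outer crossings in the sweep-around move is an idea of \cite{MWW}.

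\section{Arcs, circles and saddle morphisms}

\subsection{Matrix factorizations and gluing}
A \emph{factorization} on a finite set of legs is a free $\Z_2\times\Z$-graded module over the ring $k[x_i,y_i]$, with one pair of variables for each leg, together with an odd operator $D$ of $q$-degree $2N+1$ such that $D^2=\sum_iW(x_i,y_i)$. Infinite rank is allowed. We write $\Ext(M,M')$ for the homology of the complex of graded homomorphisms, $\MF$ for the triangulated homotopy category, and $\{\cdot\}$, $\sh{\cdot}$ for the shifts of $q$-degree and of parity. Tensor products obey the Koszul sign rule, so they are defined for unordered families.

Since $W(-x,-y)=-W(x,y)$, two legs can be glued:
\[
\#_{ij}M=M/(x_i+x_j,\;y_i+y_j)M
\]
is a factorization on the remaining legs. The factorization $\arc$ on legs $1,2$ is the Koszul factorization with left column $(x_1+x_2,y_1+y_2)$. We choose its right column to be symmetric in the two legs, which is possible because $2$ is invertible. It has an augmentation $\pi$ onto the quotient of the polynomial ring by the left column.

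The algebra
\[
J=k[x,y]/(y^2+w'(x),\;xy+b)
\]
is spanned by $1,x,\dots,x^{2N},y$, because $xw'(x)=by$ in $J$. Let $K$ be an algebraic closure of the fraction field of $k$. The critical points of $W$ over $K$ are given by $x^2w'(x)+b^2=0$, $y=-b/x$. There are $2N+2$ of them. Hence the spanning set is a basis and the critical points are non-degenerate. The involution $z\mapsto-z$ acts freely on them.

We use the following facts from \cite[Sections 2 and 3]{KR}, whose proofs are valid over $k$.
\begin{enumerate}
\item[(F1)] The partial derivatives of the potential act null-homotopically on any factorization.
\item[(F2)] If an arc is glued to a leg of $M$, then $\pi$ induces a homotopy equivalence of the result with $M$, natural in $M$. We call it a \emph{contraction}. Contractions of different arcs commute.
\item[(F3)] The circle $\#_{12}\arc$ is equivalent to the even module $J'=J\{-2N\}$. The element $1$ is represented by the top Koszul generator.
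\item[(F4)] After negating all variables, the dual of $\arc$ is $\arc\{2N\}$. Consequently, if $\gamma,\gamma'$ are matchings of $2m$ legs by arcs, and their union has $n$ circles, then
\[
\Ext(\gamma,\gamma')\cong J^{\otimes n}\{2N(m-n)\},
\]
and this module is even.
\end{enumerate}

\subsection{One-manifolds}
A marking of a compact 1-manifold $Z$ is a finite set of interior points which meets every circle. It cuts $Z$ into arcs, and gluing their factorizations gives $\wh Z$.

\begin{lemma}\label{l:marks}
Contractions identify the factorizations of all markings of $Z$ coherently in $\MF$. Diffeomorphisms act on $\wh Z$ through their isotopy classes. The element $1$ of a circle is independent of the marking and is fixed by all diffeomorphisms.
\end{lemma}

\begin{proof}
Let $Z$ be an interval. The degree zero part of $\Ext(\arc,\arc)$ is $\Lambda$, and no non-zero multiple of $\pi$ is null-homotopic. So a degree zero morphism between the factorizations of two markings is determined by its composite with the augmentation. Contractions and diffeomorphisms preserve augmentations, which proves the claims for an interval. On a circle, different ways of removing marks are compared by cutting at a mark which is retained. This suffices, since any two markings have a common refinement.

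A circle with one mark $p$ has the element $1_p$ of (F3). It is fixed by a reflection which fixes $p$, because exchanging the legs of an arc fixes the Koszul generators. For $p\ne p'$ the identification sends $1_p$ to $\lambda1_{p'}$, with $\lambda\in\Lambda^\times$. By naturality $\lambda$ does not depend on the pair of points. Three marks give $\lambda^2=\lambda$, so $\lambda=1$. Thus a diffeomorphism acts on $J'$ as the identity if it preserves orientation, and by $(x,y)\mapsto(-x,-y)$ otherwise.
\end{proof}

The element $1$ defines the \emph{birth} morphism $\eta:k\to J'$ of $q$-degree $-2N$.

\subsection{Saddle morphisms}
The saddle morphism of \cite{KR} is defined up to a scalar. We need a canonical normalization.

\begin{lemma}\label{l:saddle}
For distinct matchings $\gamma,\gamma'$ of four legs there is a generator $F$ of the degree $2N$ part of $\Ext(\gamma,\gamma')$, natural under all bijections of legs. There is also a diffeomorphism invariant \emph{death} morphism $\varepsilon:J'\to k$ of degree $-2N$. They have the following properties.
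\begin{enumerate}
\item[(a)] If we glue the two ends of an arc of $\gamma$, then $F(\id\otimes\eta)=\id_{\arc}$.
\item[(b)] If we glue the two ends of an arc of $\gamma'$, then $(\id\otimes\varepsilon)F=\id_{\arc}$.
\item[(c)] For $\gamma=(13)(24)$ and $\gamma'=(14)(23)$, the composite $\gamma\to\gamma'\to\gamma$ is a unit of $\Lambda$ times
\[
\delta=2y_1y_2-2\,\frac{x_1w'(x_1)-x_2w'(x_2)}{x_1-x_2}.
\]
\item[(d)] The composite of two saddles through three distinct matchings is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F2) and (F4),
\[
\Ext(M\otimes\arc_{ij},M')\cong\Ext(M,\#_{ij}M')\{2N\}.
\]
Up to a unit this isomorphism sends $f$ to $(\#_{ij}f)(\id\otimes\eta)$, since the identity of an arc corresponds to a generator of the lowest degree part of $J'$. Hence, for a chosen arc of $\gamma$, condition (a) determines a unique generator $F$. After closing both arcs, the condition reads $F(1\otimes1)=1$. It is therefore independent of the chosen arc, and $F$ is natural.

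Put
\[
p_1=x_2+x_4,\qquad q_1=x_3+x_4,\qquad r_1=x_1+x_4,
\]
and define $p_2,q_2,r_2$ by the same formulas in the $y_i$. Modulo $\sum x_i$, the polynomial $\sum w(x_i)$ is divisible by $p_1q_1r_1$, because $w$ is odd. Let $c$ be the quotient. Modulo $\sum x_i$ and $\sum y_i$,
\begin{equation}\label{e:proper}
\sum_iW(x_i,y_i)\equiv p_1q_2r_2+q_1p_2r_2+r_1p_2q_2+p_1q_1r_1c.
\end{equation}
As in \cite[Proposition 3.2]{KR}, each matching is thus the tensor product of a common Koszul factor and a factorization of the right side of \eqref{e:proper}.

The proofs of \cite[Propositions 4.1--4.3]{KR} give matrices over $\Z[p_i,q_i,r_i,c]$ for morphisms of degree $2N$ between these factorizations. They satisfy (d), and the composite in (c) equals $q_2^2-q_1^2c$. Each of these morphisms has a matrix entry $1$, whereas all entries of the differentials have positive degree. So it is not null-homotopic modulo any prime of $\Lambda$, and it is a unit multiple of our $F$.

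In $\Ext(\gamma,\gamma)=J\otimes J$ we have $(x_3,y_3)=-(x_1,y_1)$, $(x_4,y_4)=-(x_2,y_2)$ and
\[
y_i^2=-w'(x_i),\qquad c=\frac{w'(x_1)-w'(x_2)}{x_1^2-x_2^2}.
\]
These relations turn $q_2^2-q_1^2c$ into $\delta$, which proves (c).

Finally, close the arc $(24)$. By (a) and (c), the saddle $\arc\to\arc\otimes J'$ is a unit multiple of $\delta$. The coefficient of $x_2^{2N}$ in $\delta$ is the unit $-(4N+2)$. So (b) holds if $\varepsilon$ is a suitable unit multiple of the coefficient of $x^{2N}$. This functional is invariant under $(x,y)\mapsto(-x,-y)$. By naturality of $F$, the same $\varepsilon$ works for all $\gamma,\gamma'$ and for both arcs of $\gamma'$.
\end{proof}

\section{Crossings and total factorizations}

\subsection{The vertex and the crossing}
A crossing determines three matchings of its legs: the smoothings $\gamma_\pm$, and the matching $\gamma_0$ which follows the strands. Following \cite{KR}, let $V$ be the convolution of
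\begin{equation}\label{e:V}
\gamma_+\{-1\}\xrightarrow{\;F\;}\gamma_0\sh1\xrightarrow{\;F\;}\gamma_-\{1\}.
\end{equation}
Its module is the sum of these three terms. Its differential is the sum of their differentials, the two saddles, and a null-homotopy of their composite. It is independent of the choices up to isomorphism, since (F4) has no odd part.

By \cite[Theorem 6.1]{KR}, exchanging $\gamma_+$ and $\gamma_-$ does not change the homotopy type of $V$. That theorem is proved by invertible matrices over $\Z[p_i,q_i,r_i,c]$, so by \eqref{e:proper} it holds over $k$. We assign $V$ to a 4-valent vertex. To a crossing we assign the complex
\begin{equation}\label{e:cr}
\bigl(\gamma_-\{1\}\xrightarrow{\chi_{\rm in}}V\xrightarrow{\chi_{\rm out}}\gamma_+\{-1\}\bigr)\sh1
\end{equation}
in homological degrees $h=-1,0,1$. The maps are the inclusion and the projection.

The permutations of the legs which preserve all three matchings form a group of order four. By Lemma~\ref{l:saddle} it fixes the saddle classes. We average over this group, first the representatives of the saddles and then the null-homotopy. The complex \eqref{e:cr} then depends only on the ordered triple of matchings, and not on a numbering of the legs.

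\subsection{Total factorizations}
A \emph{diagram} may contain crossings and vertices; a \emph{graph} is a planar diagram without crossings. Cutting a diagram $T$ at marks into crossings, vertices and arcs, and gluing their complexes, gives a complex $C(T)$ over $\MF$. If $T$ is closed, we replace each chain object by its homology and use the same notation. The \emph{total factorization} is
\[
\wh T=\bigoplus_h C^h(T)\{(2N+1)h\}\sh h,\qquad D=D_0+D_1,
\]
formed before taking any homology. Here $D_0$ preserves $h$, and $D_1$ is the sum of the maps $\chi$. To fix all signs, we use this formula for a single crossing and define $\wh T$ as the glued tensor product of its pieces. No ordering of the crossings is needed. Lemma~\ref{l:marks}, applied to each edge, removes the dependence on marks.

In the total factorization of a crossing, the two copies of $\gamma_-$ form a contractible subfactorization. In the quotient, $\gamma_0$ is a subfactorization whose quotient is the contractible pair of copies of $\gamma_+$. Thus the crossing is canonically equivalent to $\gamma_0$, with no shift. For a tangle diagram $T$ with underlying abstract 1-manifold $|T|$, we obtain a canonical homotopy equivalence
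\begin{equation}\label{e:kappa}
\wh T\simeq\wh{|T|}.
\end{equation}
It does not respect $h$.

\subsection{Duality}
The complex $\Hom(\wh T,\wh{T'})$ is graded by $h$, and its differential is $d_0+d_1$, where $d_i$ raises $h$ by $i$. For any complex of this kind we write $E_1=H(d_0)$ and $E_2=H(E_1,d_1)$. These are pages of a spectral sequence converging to its total homology. Up to regrading, $E_2^h(T,T')$ consists of the homotopy classes of degree $h$ maps between the complexes $C(T)$ and $C(T')$.

Let $\bar T\cup T'$ be the closed diagram on the sphere obtained by reflecting $T$ in the boundary circle of its disc and gluing it to $T'$.

\begin{lemma}\label{l:dual}
Up to a change of $q$-degrees, and a shift of the parity of the $h$-th term by $h$, the complex $E_1(T,T')$ is isomorphic to $C(\bar T\cup T')$.
\end{lemma}

\begin{proof}
Attach arcs to the legs $i,j$ of $M$ and apply a saddle to them. This gives a natural morphism $M\to(\#_{ij}M)\otimes\arc_{ij}$. The death of a circle gives $\#_{ij}(M'\otimes\arc_{ij})\to M'$. By Lemma~\ref{l:saddle}(b), these are the unit and counit of an adjunction. So, up to a $q$-shift,
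\[
\Ext(\#_{ij}M,M')\cong\Ext(M,M'\otimes\arc_{ij})
\]
naturally in $M$ and $M'$. We may therefore cut $T$ into its pieces, which have finite rank, and dualize each piece.

The dual of an arc is given by (F4). The dual of a saddle is again a generator, hence a unit multiple of a saddle. So dualizing \eqref{e:V} and \eqref{e:cr} exchanges $\gamma_+$ and $\gamma_-$. A planar reflection has the same effect.
\end{proof}

We call a closed graph \emph{even} if its factorization is homotopy equivalent to a finitely generated free $k$-module of parity $0$. Finitely generated graded projective $k$-modules are free, so this property passes to direct summands. It also passes to extensions, whose connecting maps vanish by parity. If $T$ and $T'$ together have an even number of crossings, then an even graph in $C^h(\bar T\cup T')$ contributes to $E_1^h(T,T')$ only in parity $h$.

\subsection{Lifting morphisms}
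A morphism $\wh T\to\wh{T'}$ \emph{of level $s$} is an even cycle in $\Hom^{\ge s}(\wh T,\wh{T'})$. For two such morphisms we write $f\approx g$ if $f-g$ is the boundary of an element of $\Hom^{\ge s-1}$. This relation is compatible with composition, tensor products and gluing.

The $s$-th component of $f$ defines a chain map $C(T)\to C(T')$ of degree $s$, and $f\approx g$ implies that these chain maps are homotopic. A \emph{filtered equivalence} is a morphism of level $s$ which has an inverse of level $-s$ up to $\approx$.

\begin{lemma}\label{l:lift}
Let $\mathcal H=\bigoplus_h\mathcal H^h$ be a $\Z_2$-graded complex with finitely many non-zero summands and differential $d=d_0+d_1$. Suppose that $E_2^h=0$ for $h\le s-2$.
\begin{enumerate}
\item[(a)] A boundary which lies in $\mathcal H^{\ge s}$ is the boundary of an element of $\mathcal H^{\ge s-1}$.
\item[(b)] If $E_2^{s-1}$ has no even part, then every even cycle is homologous to a cycle in $\mathcal H^{\ge s}$.
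\end{enumerate}
\end{lemma}

\begin{proof}
If $u\in\mathcal H^{\ge t}$ and $du\in\mathcal H^{\ge t+2}$, then the component $u_t$ defines a class in $E_2^t$. If this class vanishes, then $u_t=d_1v_{t-1}+d_0v_t$ with $d_0v_{t-1}=0$, and $u-d(v_{t-1}+v_t)$ lies in $\mathcal H^{\ge t+1}$. For (a), apply this to a primitive of the given boundary as long as $t\le s-2$. For (b), apply it to the given cycle as long as $t\le s-1$.
\end{proof}

\begin{corollary}\label{c:lift}
Let $\kappa:\wh T\to\wh{T'}$ be a homotopy equivalence, and suppose that $E_2(T,T)$ and $E_2(T',T')$ are concentrated in degree $0$. If $\kappa$ and $\kappa^{-1}$ are homotopic to morphisms of levels $s$ and $-s$, then these are mutually inverse filtered equivalences, unique up to $\approx$.

All these conditions hold if $C(T)$ and $C(T')$ are equivalent to complexes concentrated in degrees $0$ and $s$ respectively.
\end{corollary}

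\begin{proof}
Apply Lemma~\ref{l:lift}(a) to the difference between each composite and the identity. Uniqueness follows from the uniqueness of inverses. The last assertion follows from Lemma~\ref{l:lift}(b).
\end{proof}

\section{The Reidemeister moves}

For each Reidemeister move, \eqref{e:kappa} identifies the total factorizations of the two sides. We lift this identification to a filtered equivalence. For the first two moves, this refines Theorems~1.1 and~1.2 of \cite{KR}.

\subsection{First Reidemeister move}

\begin{lemma}\label{l:R1}
A vertex with two adjacent legs glued together is equivalent to a finite sum of $q$-shifted arcs. The complex of a curl is equivalent to $\arc\{\mp(2N+1)\}\sh1$, placed in degree $\pm1$, where $\gamma_\pm$ is the smoothing which creates a circle. The identification of an arc with this curl lifts uniquely to a filtered equivalence of level $\pm1$.
\end{lemma}

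\begin{proof}
We follow \cite[Lemma 7.3]{KR}. Suppose that $\gamma_+$ creates a circle. By Lemma~\ref{l:saddle}(a), the first saddle in \eqref{e:V} is the identity on $\arc\otimes1$. So it has a kernel $M$, which is a sum of shifted arcs complementary to $\arc\otimes1$. The closed-up vertex is an extension of $M\{-1\}$ by $\gamma_-\{1\}=\arc\{1\}$. This extension splits by (F4). The map $\chi_{\rm in}$ is the inclusion of $\arc\{1\}$, and $\chi_{\rm out}$ is the inclusion of $M\{-1\}$ into $\arc\otimes J'\{-1\}$. After cancellation, only $(\arc\otimes1)\{-1\}$ remains, in degree $1$.

For the other curl, reverse the arrows and use Lemma~\ref{l:saddle}(b). Corollary~\ref{c:lift} gives the last assertion.
\end{proof}

\subsection{Second Reidemeister move}
Consider diagrams with two bottom and two top legs. Let $I$ be the pair of vertical arcs and $U$ the cup and cap. Juxtaposition denotes stacking.

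\begin{lemma}\label{l:theta}
If $P,P'\in\{I,U,V\}$, then $\Ext(P,P')$ is even. The modules $\Ext(I,V)$ and $\Ext(V,I)$ lie in positive $q$-degrees.
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:dual} and~\ref{l:R1}, the first claim has to be checked only for the graph $\bar V\cup V$. Filter one of its vertices as in \eqref{e:V}. The terms $\gamma_\pm$ give even graphs with one vertex. Closing the other vertex by $\gamma_0$ gives, up to $q$-shifts, a convolution of
\[
J'\longrightarrow (J'\otimes J')\sh1\longrightarrow J'.
\]
By Lemma~\ref{l:saddle}, the first map is split injective and the second is split surjective. So this convolution is an odd free module, and the term $\gamma_0\sh1$ contributes an even one.

For $\Ext(I,V)$, present $V$ with $\gamma_-=I$. By (F4), the three terms of \eqref{e:V} contribute in degrees at least $2N-1$, $2N$ and $1$. The case of $\Ext(V,I)$ is dual.
\end{proof}

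\begin{proposition}\label{p:R2}
The identification of the two sides of the second Reidemeister move lifts uniquely to a filtered equivalence of level $0$. Moreover:
\begin{enumerate}
\item[(a)] $VV$ is a summand of a finite sum of $q$-shifts of $I$, $U$ and $V$;
\item[(b)] $\id\otimes\chi_{\rm in}:VI\{1\}\to VV$ is split injective, and $\chi_{\rm out}\otimes\id:VV\to IV\{-1\}$ is split surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
Omitting shifts, the complex of the two-crossing diagram $T$ is
\[
UI\to VI\oplus UV\to II\oplus VV\oplus UU\to IV\oplus VU\to IU.
\]
By the proof of Lemma~\ref{l:R1}, the maps $UI\to UV$ and $VU\to IU$ split. Cancelling them leaves a complex $B^{-1}\to C^0\to B^1$. Here $B^{-1}$ is the sum of $VI\{1\}$ and shifted copies of $U$, while $B^1$ is the sum of $IV\{-1\}$ and shifted copies of $U$.

Let $P\in\{I,U,V\}$. Then $E_2(P,T)$ lies in degrees $-1,0,1$, and $E_2^{\pm1}$ are odd by Lemma~\ref{l:theta}. The only possible higher differential goes from $E_2^{-1}$ to $E_2^1$, and it vanishes by parity. The limit of the spectral sequence is $\Ext(P,I)$, by \eqref{e:kappa}, and this module is even. Hence $E_2^{\pm1}=0$.

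In particular, $\Ext(P,C^0)\to\Ext(P,B^1)$ is onto. Letting $P$ run over the summands of $B^1$, we see that $C^0\to B^1$ is split surjective. The same argument with $E_2(T,P)$ shows that $B^{-1}\to C^0$ is split injective. Split maps in a triangulated category have complements, so $C(T)$ is equivalent to one object in degree $0$. Corollary~\ref{c:lift} now gives the filtered equivalence. It follows that $C^0\simeq B^{-1}\oplus I\oplus B^1$, which proves (a).

The map $VI\{1\}\to II\oplus VV$ has a left inverse. Its component $II\to VI\{1\}$ vanishes by the degree bound in Lemma~\ref{l:theta}. This proves the first half of (b), and the second half is dual.
\end{proof}

\begin{corollary}\label{c:five}
A closed graph with at most five vertices is even.
\end{corollary}

\begin{proof}
A connected 4-valent graph on the sphere with $v\ge1$ vertices has $2v$ edges and $v+2$ faces. If $v\le5$, then $4v<3(v+2)$, so there is a monogon or a bigon. Use Lemma~\ref{l:R1}, Proposition~\ref{p:R2}(a) and induction.
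\end{proof}

\subsection{A circle over a graph}
Let $Z$ be a diagram with four legs. Let $T_Z$ be the six-legged diagram in which an extra strand passes over two adjacent legs of $Z$. Let $T'_Z$ be the diagram with the same endpoints in which that strand passes over the other two legs. Everything below also holds, with the same proofs, for a strand passing under the legs.

\begin{lemma}\label{l:key}
Let $Z,Z'\in\{I,U,V\}$ and $\Omega=\bar T_Z\cup T'_{Z'}$. All graphs in $C^h(\Omega)$ with $h\ne0$ are even, and $H^h(C(\Omega))=0$ for $h\le-2$.
\end{lemma}

\begin{proof}
The diagram $\Omega$ consists of the graph $\bar Z\cup Z'$ and a circle which passes over the four connections between $\bar Z$ and $Z'$. It has four crossings and at most two vertices. In a resolution of non-zero degree at least one crossing is smoothed, so Corollary~\ref{c:five} gives the first claim.

If $Z$ or $Z'$ is a smoothing, two second Reidemeister moves remove all crossings, and the homology lies in degree $0$. So let $Z=Z'=V$. We show that $H^h$ vanishes for $h<-2$, and that $H^{-2}$ is both torsion-free and torsion.

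\smallskip\noindent\emph{Step 1: shortening the complex.}
The diagram $T_V$ has a triangular face. At each crossing, one smoothing joins the two sides of this face and turns it into a bigon. As in the second Reidemeister move, this smoothing is $\gamma_-$ at one crossing and $\gamma_+$ at the other. Hence one component of $C^{-2}(T_V)\to C^{-1}(T_V)$ is the map $VI\to VV$, tensored with an arc. Likewise, one component of $C^1(T_V)\to C^2(T_V)$ is $VV\to IV$, tensored with an arc.

By Proposition~\ref{p:R2}(b), $C(T_V)$ is equivalent to a complex in degrees $-1,0,1$ whose terms are summands of the original ones. The same holds for $T'_V$. By Lemma~\ref{l:dual}, $C(\Omega)$ is equivalent to a complex which starts in degree $-2$ with a summand of the free module $C^{-2}(\Omega)$. Therefore $H^h=0$ for $h<-2$, and $H^{-2}$ is torsion-free.

\smallskip\noindent\emph{Step 2: the homology over $K$.}
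It remains to show that $C(\Omega)\otimes_kK$ has homology only in degree $0$. By (F1), this complex is the direct sum of its localizations at \emph{colorings}. A coloring assigns a critical point of $W$ to every leg of every piece, with opposite points at glued legs. Each summand is computed by gluing the localized pieces.

Call a matching \emph{compatible} if the two ends of each of its arcs have opposite colors. An incompatible matching becomes contractible, since one of its Koszul entries is a unit. The three matchings of four legs cannot all be compatible, because $z\ne-z$ for every critical point $z$. If two of them are compatible, then the saddle between them becomes an equivalence. Indeed, the polynomial $\delta$ of Lemma~\ref{l:saddle}(c) takes at $(z,z)$ the value $4y^2-2xw''(x)$. This is minus the Hessian of $W$ at $z$, so it is non-zero.

There are thus three possibilities at a crossing.
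\begin{enumerate}
\item[(i)] The matching $\gamma_0$ is incompatible. Then $V$ is an extension of $\gamma_+\{-1\}$ by $\gamma_-\{1\}$, which splits by (F4). The complex \eqref{e:cr} is contractible.
\item[(ii)] Only $\gamma_0$ is compatible. Then \eqref{e:cr} is concentrated in degree $0$.
\item[(iii)] The matchings $\gamma_0$ and $\gamma_\pm$ are compatible, for one choice of sign. Then $V$ is contractible, and \eqref{e:cr} is concentrated in degree $\pm1$.
\end{enumerate}

Consider a coloring which contributes to homology. Case (i) does not occur, so the circle has a single pair of colors $\pm z$. Orient each mark colored $\pm z$ from its leg of color $z$ to its leg of color $-z$. This orients the circle. At each vertex some matching is compatible, so the oriented edges of $\bar V\cup V$ form a 1-cycle $\zeta$.

Case (iii) occurs exactly at the crossings of the circle with $\zeta$. There the compatible smoothing is the oriented one, so the degree is the sign of the crossing, up to a universal sign. Since the circle is always on top, the total degree is, up to sign, the intersection number of the circle with $\zeta$ on the sphere. This number is zero.
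\end{proof}

\subsection{Third Reidemeister move}
Now let $Z$ be a crossing or a vertex. We call the two crossings of the extra strand \emph{outer}. The \emph{inner degree} is the contribution of $Z$ to $h$; it is zero if $Z$ is a vertex. Replacing the outer crossings by $\gamma_0$ identifies both $\wh{T_Z}$ and $\wh{T'_Z}$ with $\wh Z\otimes\arc$. This gives a homotopy equivalence $\kappa:\wh{T_Z}\to\wh{T'_Z}$ which preserves the inner degree. If $Z$ is a crossing, then $\kappa$ represents the identification given by \eqref{e:kappa}.

\begin{proposition}\label{p:R3}
The map $\kappa$ is homotopic to a filtered equivalence of level $0$, unique up to $\approx$. The equivalence and the homotopy can be chosen so that they do not lower the inner degree.
\end{proposition}

\begin{proof}
Let $\mathcal H\subset\Hom(\wh{T_Z},\wh{T'_Z})$ be the subcomplex of maps which do not lower the inner degree. Filter its complex $(E_1,d_1)$ by the change $i\ge0$ of the inner degree. By Lemma~\ref{l:dual}, the quotients are sums of the complexes $C(\Omega)$ of Lemma~\ref{l:key}, with $C^{h-i}(\Omega)$ placed in degree $h$. Hence $E_2^h=0$ for $h\le-2$.

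All graphs which contribute to $E_1^{-1}$ are even, since $-1-i\ne0$. So $E_1^{-1}$ is odd. Lemma~\ref{l:lift}(b) shows that $\kappa$ is homologous in $\mathcal H$ to a morphism of level $0$. The same argument applies to $\kappa^{-1}$.

Second Reidemeister moves remove all crossings from $\bar T_Z\cup T_Z$ and from $\bar T'_Z\cup T'_Z$. By Lemma~\ref{l:dual} and Proposition~\ref{p:R2}, the pages $E_2(T_Z,T_Z)$ and $E_2(T'_Z,T'_Z)$ are concentrated in degree $0$. Now apply Corollary~\ref{c:lift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:inv}]
The Reidemeister moves are covered by Lemma~\ref{l:R1} and Propositions~\ref{p:R2} and~\ref{p:R3}. We claim that all closed graphs are even.

The cone of the equivalence $C(T_V)\to C(T'_V)$ is contractible, so each of its terms is a summand of the sum of its two neighbors. Hence the triangle graph in $C^0(T_V)$ is a summand of a sum of $q$-shifts of the flipped triangle and of graphs with fewer vertices. By a lemma of Steinitz (see \cite[Section 1]{CE}), any connected 4-valent planar graph with a vertex can be transformed by triangle flips into one with a monogon or a bigon. The claim follows by induction on the number of vertices, as in Corollary~\ref{c:five}.

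This proves freeness, and it shows that taking the homology of a graph commutes with base change. The $\Z_2$-degree comes from the shift $\sh1$ in \eqref{e:cr}. Finally, the Euler characteristic of \eqref{e:cr}, with signs for both the parity and $h$, is \eqref{e:KV}. Opposite crossings have the same vertex $V$, so the Kauffman skein relation holds. Together with invariance, Lemma~\ref{l:R1} and multiplicativity, this identifies the Euler characteristic with the Kauffman polynomial.
\end{proof}

\section{Cobordisms}

\subsection{The morphism of a movie}\label{s:movies}
A generic cobordism misses $\{\infty\}\times[0,1]$ and is presented by a movie. We assign morphisms to its steps as follows.
\begin{itemize}
\item A planar isotopy acts by relabeling the pieces of the diagram.
\item A Reidemeister move acts by the filtered equivalence of Section~4.
\item A birth, a saddle and a death act by $\eta$, $F$ and $\varepsilon$, at level $0$.
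\end{itemize}
Up to $\approx$, these morphisms involve no choices. They are therefore natural under diffeomorphisms of diagrams and compatible with changes of marking.

The level of a movie is the signed number of its first Reidemeister moves. These moves are the zeros of the normal vector field given by the direction of projection. So the level is the relative normal Euler number $e(\Sigma)$. We fix its sign so that creating a curl whose complex lies in degree $1$ has $e=1$.

On total factorizations a movie has $q$-degree $-2N\chi(\Sigma)$. Undoing the shifts $\{(2N+1)h\}$ gives the degree stated in Theorem~\ref{t:main}.

By construction, \eqref{e:kappa} identifies the unfiltered morphism of a movie with the composite of the births, saddles and deaths of the underlying abstract 1-manifolds.

\subsection{Movie moves}
By the theorem of Carter and Saito \cite{CS}, two movies of isotopic surfaces in $\mathbb R^3\times[0,1]$ are related by planar isotopies, exchanges of distant events, and fifteen types of local moves. The theorem does not require orientability. We number the moves MM1--MM15 as in \cite[Section 8]{BN}. Each is read in both directions and with all admissible crossings.

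\begin{proposition}\label{p:MM}
Movies of isotopic cobordisms in $\mathbb R^3\times[0,1]$ induce the same morphism up to $\approx$.
\end{proposition}

\begin{proof}
Planar isotopies are accounted for by naturality and Lemma~\ref{l:marks}. Distant events commute, because they are even maps of different tensor factors.

Consider the two sides $f,g:\wh T\to\wh{T'}$ of a local move. They have the same level $s$, since the Euler number is an isotopy invariant. We first compare them without the filtration.
\begin{itemize}
\item In MM1--MM10 there are only Reidemeister moves, and $|T|$ is a union of intervals. Both sides are the identity of a matching.
\item MM11 cancels a saddle against a birth or a death. This is Lemma~\ref{l:saddle}(a) or (b).
\item In MM12 and MM14, both sides are the birth, or both are the death, of one circle, up to a diffeomorphism of that circle. The maps $\eta$ and $\varepsilon$ are diffeomorphism invariant.
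\item In MM13 and MM15, both sides are one saddle between the same two matchings. They agree by the naturality of $F$.
\end{itemize}
Thus $f$ and $g$ are homotopic. By (F3) and (F4), their common class is non-zero.

In each of these moves $\bar T\cup T'$ is a diagram of an unlink. For MM1--MM11, the diagrams $T$ and $T'$ present the same trivial tangle. For MM12 and MM13, the union has just one crossing. For MM14 and MM15, one strand lies entirely above or below a crossingless remainder.

By Lemma~\ref{l:dual} and Theorem~\ref{t:inv}, $E_2(T,T')$ is therefore concentrated in a single degree $h_0$. There is a non-zero class of level $s$, so $h_0\ge s$. Lemma~\ref{l:lift}(a) gives $f\approx g$.
\end{proof}

\subsection{The sweep-around move}
A generic isotopy of surfaces in $S^3\times[0,1]$ crosses $\{\infty\}\times[0,1]$ finitely many times. Each such crossing inserts into the movie a \emph{sweep-around}; see \cite[Section 1]{MWW} and, for non-orientable surfaces, \cite[Section 3]{LS}. In a sweep-around, a diagram $L$ is the closure of a two-ended tangle $T$. The closing strand passes across $T$ above it, and then returns below it.

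\begin{proposition}\label{p:sweep}
The morphism $\varphi$ of a sweep-around satisfies $\varphi\approx\id$.
\end{proposition}

\begin{proof}
Let $L=L_0,L_1,\dots,L_m=L$ be the frames of the movie. Call the crossings of $T$ inner and all other crossings outer. Replacing every outer crossing by $\gamma_0$ and contracting arcs gives a homotopy equivalence $\rho_t:\wh{L_t}\to\wh L$. It preserves the inner degree, as do its inverse and the homotopies. Both $\rho_0$ and $\rho_m$ are the identity.

Let $f_t:\wh{L_t}\to\wh{L_{t+1}}$ be the morphism of one step. We claim that $f_t$ has a representative for which $\rho_{t+1}f_t$ is homotopic to $\rho_t$ by a homotopy which does not lower the inner degree. For a planar isotopy this follows from naturality. A first or second Reidemeister move involves only outer crossings, and the claim follows from the definition of $f_t$. In a third move, the moving strand passes over or under an inner crossing, and the claim is Proposition~\ref{p:R3}.

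Composing these homotopies, we obtain $\varphi-\id=du$, where $u$ does not lower the inner degree. On $\wh L$ the inner degree is $h$. The level of $\varphi$ is $0$, since the sweep-around is isotopic to a product in $S^3\times[0,1]$. Hence $\varphi\approx\id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Propositions~\ref{p:MM} and~\ref{p:sweep}, the filtered morphism of a movie depends, up to $\approx$, only on the isotopy class of $\Sigma$ in $S^3\times[0,1]$. Let $C(\Sigma)$ be the induced homotopy class of chain maps. Its degrees were computed in subsection~\ref{s:movies}. Compatibility with identities, composition and split unions holds by construction.
\end{proof}

\subsection{Total homology and state surfaces}

\begin{proof}[Proof of Theorem~\ref{t:tqft}]
(a) Take the spectral sequence of the filtered complex $\wh L$. Morphisms related by $\approx$ agree from its second page on. Once the components are oriented, \eqref{e:kappa} identifies the limit with $(J')^{\otimes\ell}$.

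All our maps commute with multiplication by the variables at points which persist through a step of the movie. So an oriented saddle which merges two circles is a $J$-bilinear map with $1\otimes1\mapsto1$, that is, the multiplication. An oriented saddle which splits a circle is a bimodule map $J\to J\otimes J$ with counit $\varepsilon$. It is therefore the comultiplication of the Frobenius algebra $(J,\varepsilon)$. This proves the claim for oriented cobordisms.

In general, extend scalars to $K$ and decompose the total homology of each frame by critical points. A non-zero contribution to the total map requires a locally constant function from the orientation double cover of $\Sigma$ to the critical points, which changes sign under the deck transformation. Since $z\ne-z$, no such function exists if $\Sigma$ is non-orientable. As $J$ is free over $k$, the total map is then zero.

(b) The argument parallels the use of extreme states in Khovanov homology; cf.\ \cite{SS}. Let $L$ have $n$ crossings, and let its $\gamma_+$ smoothing have $m$ circles. The state surface has a movie with $m$ births, followed by a curl of degree $1$ and a saddle for each crossing. In the top homological degree, the map of a curl is a unit multiple of the birth of its small circle, by Lemma~\ref{l:R1}. The saddle cancels this birth. Hence the image of $1$ is a unit multiple of $1^{\otimes m}$, which generates the lowest $q$-degree part of $C^n(L)$.

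At each crossing, the image of $\chi_{\rm out}$ in homology is killed by the saddle $\gamma_+\to\gamma_0$, by \eqref{e:V}. By assumption this saddle merges two circles, so it is injective in the lowest $q$-degree. Thus there are no non-zero boundaries in that degree, and the class of $1^{\otimes m}$ is non-zero over both $k$ and $\Q$.
\end{proof}

\end{document}
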